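\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Cf}{\mathfrak{C}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
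\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\wick}[1]{{:}#1{:}}

\title{Wick square of the GFF in dimension two\\ The occupation field determines the loop-soup clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the Brownian loop soup in a planar domain, at any subcritical or critical intensity, and we prove that its renormalized occupation field and the collection of its closed clusters determine each other. In particular, the associated conformal loop ensemble is a measurable function of the occupation field, for every $\kappa\in(8/3,4]$. At criticality, this means that the Wick square of the Gaussian free field determines the field up to one independent fair sign per cluster, which settles a question going back to Qian and Werner. As a consequence, the two-valued set $\Ab_{-b,b}$, which is the continuum analog of a two-sided level set, is determined by the Wick square if and only if $b$ is at least the height gap.

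The proof extracts a finite Ising model from the Wick square, and applies the switching lemma to it. The corresponding random current is a random walk loop soup observed at sparse random times, and we show that it retains all macroscopic connections.
\end{abstract}

\tableofcontents

\section{Introduction} \label{sec:intro}

A planar Brownian loop soup (BLS) gives rise to two objects of a rather different nature. The first one is geometric: it is the partition of the loops into clusters. The second one is a random distribution, the occupation field, which records the time spent by the loops and forgets everything else. We show in this paper that they contain exactly the same information, at every intensity for which there is more than one cluster.

\subsection{Background: Brownian loop soup} \label{subsec:background}

Let $D$ be a bounded Jordan domain. The BLS $\Lc$ in $D$ with intensity $\alpha>0$, introduced by Lawler and Werner \cite{LW04}, is a conformally invariant Poisson process of Brownian loops. Two loops belong to the same \emph{cluster} if they are joined by a finite chain of intersecting loops. Sheffield and Werner \cite{SW12} proved that there is a single cluster when $\alpha>1/2$, while for $\alpha\le 1/2$, the outer boundaries of the outermost clusters form a conformal loop ensemble $\mathrm{CLE}_\kappa$, where $\kappa\in(8/3,4]$ and $\alpha=(3\kappa-8)(6-\kappa)/(4\kappa)$. We call \emph{closed cluster} the closure of the union of the loops in a cluster, and we denote by $\Cf(\Lc)$ the collection of all closed clusters, outermost or not.

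The loops spend an infinite amount of time in each open set. Le Jan \cite{LJ11} showed that, after subtracting the expectation, this time defines a random distribution $X_\Lc$, the \emph{occupation field}. For $\alpha=1/2$, it has the law of $\frac12\wick{\Phi^2}$, where $\wick{\Phi^2}$ is the Wick square of a Gaussian free field (GFF) $\Phi$ with zero boundary conditions.

Lupu \cite{Lu16} discovered how to include the signs in this isomorphism on metric graphs. The continuum form of his coupling, obtained in \cite{QW19,ALS23,JLQ23}, is as follows. Take $\alpha=1/2$ and, conditionally on $\Lc$, give independent fair signs $\sigma_C$ to the closed clusters. Then, with $\nu_C$ a suitable Minkowski content measure of $C$,
\begin{equation}\label{eq:coupling}
\Phi:=\sum_{C\in\Cf(\Lc)}\sigma_C\,\nu_C \quad\text{is a GFF, and}\quad \tfrac12\wick{\Phi^2}=X_\Lc .
\end{equation}
Moreover, the $\mathrm{CLE}_4$ produced by $\Lc$, together with the signs of the outermost clusters, is the Miller--Sheffield ensemble of level loops of $\Phi$.

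\subsection{Motivation: occupation field and connectivity}

On the lattice, Gao, Nolin and Qian used the geometry of the clusters to study the level sets of the occupation field, and thus the two-sided level sets of the discrete GFF. Their estimates on the contacts between clusters \cite{GNQ1}, see also \cite{BGNQ25}, yield crossings with a low occupation time which run between the clusters \cite{GNQ2}. For the discrete GFF, crossings at a bounded height were obtained recently by Fang and Xu \cite{FX26}. Here, we are interested in the opposite direction: can the clusters be read off from the occupation field, once the scaling limit has been taken?

On a metric graph this is immediate, since the clusters are the components of the set where the occupation field is positive. In the continuum, $X_\Lc$ has no pointwise values, and an infinite constant has been subtracted from it, so that there is no zero set to look at. As far as we know, the question goes back to the work of Qian and Werner \cite{QW19} on the coupling between the BLS, $\mathrm{CLE}_4$ and the GFF, and it has remained open for every $\alpha\in(0,1/2]$.

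The closest results concern $\alpha=1/2$, and they point in both directions. On the one hand, the \emph{signed} field $\Phi$ determines its level lines \cite{SS13}, the $\mathrm{CLE}_4$ \cite{ASW19}, and all the clusters \cite{ALS23}. These proofs rest on the Markov property of $\Phi$, which involves the signs of the boundary values. On the other hand, Lehmkuehler, Qian and Werner \cite{LQW24} showed that the occupation field does \emph{not} determine the set of points visited by the loops.

\subsection{Main results: reconstruction of the clusters}

We say that a random variable is \emph{determined} by another one if it is almost surely (a.s.) equal to a measurable function of it. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Lc$ be a BLS in $D$ with intensity $\alpha\in(0,1/2]$. Then $\Cf(\Lc)$ is determined by $X_\Lc$, and $X_\Lc$ is determined by $\Cf(\Lc)$. In particular, the $\mathrm{CLE}_\kappa$ associated with $\Lc$ is determined by $X_\Lc$.
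\end{theorem}

The first assertion is the substantial one. The range of $\alpha$ is optimal, since $\Cf(\Lc)=\{\ol D\}$ for $\alpha>1/2$, and taking closures is necessary by \cite{LQW24}. In view of \eqref{eq:coupling}, Theorem~\ref{thm:main} immediately describes what is lost by squaring the GFF.

\begin{corollary}\label{cor:gff}
In the decomposition $\Phi=\sum_C\sigma_C\nu_C$, the sets $C$ and the measures $\nu_C$ are determined by $\wick{\Phi^2}$. Conditionally on $\wick{\Phi^2}$, the signs $\sigma_C$ are independent and fair.
\end{corollary}

Next, let $2\lambda$ be the height gap of the GFF. For $b\ge\lambda$, the two-valued set $\Ab_{-b,b}$ of \cite{ASW19} plays the role of the set of points joined to the boundary by a path on which $|\Phi|\le b$. The corresponding lattice set is a function of the squared field at every level. In the continuum, there is a threshold.

\begin{corollary}\label{cor:tvs}
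Let $b\ge\lambda$. The set $\Ab_{-b,b}$ is determined by $\wick{\Phi^2}$ if and only if $b\ge2\lambda$.
\end{corollary}

All these results, including the subcritical ones, are derived from one statement on the GFF with positive boundary conditions. It involves the first passage set of \cite{ALS20a}, which is the sign cluster of the boundary (see Section~\ref{subsec:fps}).

\begin{theorem}\label{thm:fps}
Let $\Psi$ be a GFF in $D$ with constant boundary value $a>0$. Let $A$ be its first passage set down to level $0$, and $\nu$ the associated measure. Then $A$ is determined by $\wick{\Psi^2}$, and $\Eb[\Psi \mid \wick{\Psi^2}]=\nu$.
\end{theorem}

The proof of Theorem~\ref{thm:fps} has three ingredients.
\begin{itemize}
\item \emph{An Ising model in the Wick square.} We observe $\Psi$ at about $n^2$ points, through independent noises, with a signal-to-noise ratio $t/n$, and we keep only the absolute values of the observations. For each fixed $t$, these data can be simulated from $\wick{\Psi^2}$, up to an error which vanishes in total variation as $n\to\infty$. Up to a similar error, the missing signs form a ferromagnetic Ising model.

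\item \emph{Switching.} By the switching lemma \cite{GHS70,Ai82}, the probability of a connection in a random current is at most the \emph{square} of the corresponding spin correlation. Here, the current is a loop soup, as in \cite{LW16}. Informally, both the connection probability and the spin correlation approximate the same conditional probability $p$ given the Wick square, so that $p\le p^2$ and $p\in\{0,1\}$.

\item \emph{Contacts.} The current only sees the loops at sparse random times, and it could thus miss their intersections. We show that this does not happen for macroscopic loops when $t$ is large.
\end{itemize}
The relation between the signs of a GFF, random currents and loop soups is taken from Lupu and Werner \cite{LW16}. A switching identity for loop soups on metric graphs was found by Werner \cite{We25}; we only need the classical lemma. Comparing two conditionally independent copies of a field is a standard device, used for instance in \cite{SS13}, and in \cite{GS24} for a different reconstruction problem.

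\subsection{Structure of the paper}

Section~\ref{sec:prelim} contains the results that we take from the literature, and a few consequences of them. In Section~\ref{sec:switch}, we use the switching lemma to bound the variance of a Gaussian vector given its absolute value. This bound is evaluated in Section~\ref{sec:marks}, for a random walk loop soup with marks. We transfer it to the continuum in Section~\ref{sec:transfer}, where Theorem~\ref{thm:fps} is proved. Finally, Theorem~\ref{thm:main} and Corollary~\ref{cor:tvs} are deduced in Section~\ref{sec:clusters}.

\section{Preliminaries} \label{sec:prelim}

We fix our normalizations in Section~\ref{subsec:notation}. We then discuss the topology of the clusters in Section~\ref{subsec:clusters}, and first passage sets in Section~\ref{subsec:fps}.

\subsection{Notation and conventions} \label{subsec:notation}

We write $B(z,r)$ for the open disk with center $z$ and radius $r$. Brownian motion has generator $\Delta$. For an open set $O$, the Green's function $G_O$ is the kernel of $(-\Delta)^{-1}$ with Dirichlet boundary conditions, extended by $0$ outside $O$. We let $G:=G_D$ and
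\[
g(x,y):=G(x,y)+\frac1{2\pi}\log|x-y|.
\]
A \emph{test function} is a smooth non-negative function $f$ with compact support in $D$, and $G_O(f,f):=\iint f(x)G_O(x,y)f(y)\,dx\,dy$.

The GFF with boundary value $a$ is the Gaussian field $\Psi$ with mean $a$ and covariance $G$. A subscript $\eps$ denotes convolution with a smooth radial probability density supported in $B(0,\eps)$. The Wick square is the limit in $L^2$
\[
\wick{\Psi^2}(f):=\lim_{\eps\to0}\int f(x)\big(\Psi_\eps(x)^2-\Var\,\Psi_\eps(x)\big)\,dx .
\]

The BLS with intensity $\alpha$ is the Poisson process with intensity measure
\[
\alpha\int_D\int_0^\infty \frac1s\,p^D_s(z,z)\,\Pb^D_{s,z}\,ds\,dz,
\]
where $p^D$ is the heat kernel and $\Pb^D_{s,z}$ is the law of the bridge in $D$ from $z$ to $z$ with duration $s$. The field $X_\Lc$ is the limit, as $\delta\to0$, of the centered occupation measure of the loops with duration at least $\delta$. It is additive under the superposition of independent loop soups. We denote by $\mu^\exc$ the measure on Brownian excursions in $D$ from $\partial D$ to $\partial D$, normalized so that its mean occupation measure is the Lebesgue measure.

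All the objects in Theorems~\ref{thm:main} and~\ref{thm:fps} are conformally invariant, so we are free to choose $D$ in each proof. Recall also that $U$ is determined by $V$ if and only if two copies of $U$ which are conditionally independent given $V$ coincide a.s. Constants $c,C\in(0,\infty)$ may change from one occurrence to the next, and they may depend on $a$ and on the test function.

\subsection{Clusters of the loop soup} \label{subsec:clusters}

In this section, $\alpha\in(0,1/2]$. We identify a cluster with the union of its loops. In the unit disk, the outermost clusters stay away from the boundary and form a locally finite family \cite{SW12}. By conformal invariance, this gives the following.

\begin{theorem}[\cite{SW12}]\label{thm:SW}
Let $O$ be a bounded simply connected domain. For a BLS in $O$, a.s., the clusters which meet any given compact subset of $O$ are all contained in one compact subset of $O$.
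\end{theorem}

Right after a stopping time, a Brownian path makes arbitrarily small circuits around its position at that time. We will use this in the following form.
\begin{itemize}
\item[(H)] Let $E\subseteq\ol D$ be a connected set with more than one point. Almost every Brownian path, loop or excursion which meets $\ol E\cap D$ also meets $E$, and the two hitting times are equal.
\end{itemize}
Let $F\subseteq\ol D$ be a deterministic compact connected set with more than one point, and let $\Lambda(F,\Lc)$ be the closure of the union of $F$ and of the clusters meeting $F$. By (H) and Palm's formula, a.s.\ every loop meeting $\Lambda(F,\Lc)$ belongs to one of these clusters. Conditionally on $\Lambda(F,\Lc)$, the other loops form a BLS in $D\setminus\Lambda(F,\Lc)$, see \cite{SW12}. We refer to these two facts as the \emph{Markov property}.

The next lemma is well known for outermost clusters, but we need it for all of them.

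\begin{lemma}\label{lem:topology}
Almost surely, the closed clusters are pairwise disjoint compact subsets of $D$, and for each $\eps>0$, only finitely many of them have a diameter larger than $\eps$.
\end{lemma}

\begin{proof}
They are compact subsets of $D$ by Theorem~\ref{thm:SW}. Let $\Cc\ne\Cc'$ be two clusters. Palm's formula allows us to use the Markov property with a loop of $\Cc$ in the role of $F$. Hence, $\Cc'$ is a cluster of a BLS in a component of $D\setminus\ol\Cc$. If this component is simply connected, then $\ol{\Cc'}\cap\ol\Cc=\emptyset$ by Theorem~\ref{thm:SW}. Otherwise, it is the component adjacent to $\partial D$, and some polygonal path $F$ with rational vertices meets both $\partial D$ and $\Cc'$ while avoiding $\ol\Cc$. The set $\Lambda((F\cap D)\cup\partial D,\Lc)$ contains $\ol{\Cc'}$, and $\Cc$ is a cluster of a BLS in one of its complementary components, which are simply connected. We conclude again by Theorem~\ref{thm:SW}.

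If infinitely many clusters have a diameter larger than $\eps$, then infinitely many of them cross some annulus $B(z,2r)\setminus B(z,r)$ with rational parameters. For each $\delta>0$, this annulus is then crossed by a chain of loops with diameters less than $\delta$. This is a tail event, so it suffices to check that the annulus is crossed with probability less than $1$. For this, we may enlarge $D$ so that it contains $B(z,2r)$. By Theorem~\ref{thm:SW}, there is $r'<2r$ such that, with positive probability, the clusters of the BLS in $B(z,2r)$ which meet $\ol{B(z,r)}$ remain in $B(z,r')$. Independently, with positive probability, no loop meets both $B(z,r')$ and $\partial B(z,2r)$.
\end{proof}

\subsection{First passage sets} \label{subsec:fps}

Let $a>0$, let $\Lc$ be a BLS with intensity $1/2$, and let $\Xi$ be an independent Poisson process of excursions with intensity $\frac{a^2}2\mu^\exc$. We write $X_\Xi$ for the occupation measure of $\Xi$. Let $A^\circ$ be the union of the excursions and of the clusters that they meet, and let
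\[
A=A(\Lc\cup\Xi):=\ol{A^\circ}\cup\partial D .
\]
The following results are due to Aru, Lupu and Sep\'ulveda.

\begin{theorem}[{\cite{ALS20a}, \cite[Section 5]{ALS20b}}]\label{thm:ALS}
One can couple $(\Lc,\Xi)$ with a GFF $\Psi$ with boundary value $a$, in such a way that:
\begin{enumerate}[(i)]
\item $\frac12\wick{\Psi^2}=X_\Lc+X_\Xi$;
\item $A$ is the first passage set of $\Psi$ down to level $0$. It is determined by $\Psi$, it has zero Lebesgue measure, and $\Psi=\nu+\Phi^A$. Here, $\nu$ is a non-negative measure carried by $A$ and determined by $A$, and conditionally on $A$, the field $\Phi^A$ is a GFF in $D\setminus A$ with zero boundary conditions.
\end{enumerate}
\end{theorem}

From now on, $W:=\wick{\Psi^2}$. We need three simple facts about this coupling. Much finer results on Wick powers given $A$ can be found in \cite{Lu25}.

\begin{lemma}\label{lem:wick}
For every test function $f$, a.s.,
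\begin{enumerate}[(i)]
\item $\Eb[\Psi(f)\mid W,A]=\nu(f)$,
\item $\Var(W(f)\mid A)=2\iint f(x)\,G_{D\setminus A}(x,y)^2f(y)\,dx\,dy$,
\item the support of $\nu$ in $D$ is $A\cap D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_\eps(x,y):=\Eb[\Phi^A_\eps(x)\Phi^A_\eps(y)\mid A]$ and $v_\eps(x):=\Var\,\Psi_\eps(x)-K_\eps(x,x)\ge0$. Then $W(f)$ is the limit in $L^2$ of
\begin{equation}\label{eq:three}
\int f\,(\nu_\eps^2-v_\eps)+2\int f\,\nu_\eps\Phi^A_\eps+\int f(x)\big(\Phi^A_\eps(x)^2-K_\eps(x,x)\big)dx .
\end{equation}
We first show that the middle term tends to $0$. Both $\Eb[\nu_\eps(x)^2]\le\Eb[\Psi_\eps(x)^2]$ and $K_\eps(x,y)$ are at most $C\log(1/\eps)$. If $\nu_\eps(x)>0$, then $\dist(x,A)\le\eps$. Since $A$ is connected and contains $\partial D$, the Beurling estimate then gives $K_\eps(x,y)\le C\eps^{1/4}\log(1/\eps)$ for $|x-y|\ge\sqrt\eps$. Therefore,
\[
\Eb\Big[\Big(\int f\,\nu_\eps\Phi^A_\eps\Big)^2\Big]=\iint f(x)f(y)\,\Eb[\nu_\eps(x)\nu_\eps(y)K_\eps(x,y)]\,dx\,dy\le C\eps^{1/4}\log^2(1/\eps).
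\]
It follows that $W$ is unchanged if $\Phi^A$ is replaced by $-\Phi^A$. This operation preserves the law of $(A,\Phi^A)$, which proves (i). The first term in \eqref{eq:three} is determined by $A$, and the last one has conditional variance $2\iint fK_\eps^2f$, which proves (ii).

For (iii), let $B$ be a disk with rational parameters such that the concentric disk $2B$ is contained in $D$, and take $f\ge\ind_B$ supported in $2B$. The first term in \eqref{eq:three} converges in $L^2$ to $\Eb[W(f)\mid A]$. Hence, on the event $\{\nu(2B)=0\}$, we have $\liminf_{\eps}\int_Bv_\eps<\infty$ a.s. For $x\in B\setminus A$, Koebe's theorem gives $\lim_\eps v_\eps(x)\ge-\frac1{2\pi}\log\dist(x,A)-C$. By Fatou's lemma, $\log\dist(\cdot,A)$ is thus integrable on $B$. On the other hand, if $A$ meets $B$, then $A\cap B$ contains an arc of a Brownian path. The $r$-neighborhood of such an arc has an area of order $1/\log(1/r)$ as $r\to0$ \cite[Chapter VI]{LG92}, and $\int_0\frac{dr}{r\log(1/r)}=\infty$, so that $\log\dist(\cdot,A)$ is not integrable on $B$. We conclude that $\nu(2B)=0$ implies $A\cap B=\emptyset$.
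\end{proof}

By (i), we have the orthogonal decomposition
\begin{equation}\label{eq:orthogonal}
\Eb\big[\Var(\Psi(f)\mid W)\big]=\Eb\big[G_{D\setminus A}(f,f)\big]+\Eb\big[\Var(\nu(f)\mid W)\big].
\end{equation}
The purpose of the next three sections is to show that the left-hand side is at most $\Eb[G_{D\setminus A}(f,f)]$.

\section{Switching inequality} \label{sec:switch}

In this section, we prove a finite-dimensional version of the desired inequality. Let $T$ be a finite set, let $P$ be a symmetric $T\times T$ matrix with non-negative entries and spectral radius less than $1$, and let $\beta\in[0,\infty)^T$. Consider the Gaussian vector $Y\in\Rb^T$ with density proportional to
\begin{equation}\label{eq:density}
\exp\Big(-\tfrac12\,y\cdot(I-P)y+\beta\cdot y\Big),
\end{equation}
and write $|Y|:=(|Y_x|)_{x\in T}$.

We associate with $(P,\beta)$ a Poisson process of sequences $(x_1,\ldots,x_k)\in T^k$, $k\ge1$. They are of two kinds, \emph{cycles} and \emph{arcs}, with respective intensities
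\begin{equation}\label{eq:intensities}
\frac1{2k}P_{x_1x_2}\cdots P_{x_{k-1}x_k}P_{x_kx_1}\qquad\text{and}\qquad\frac12\,\beta_{x_1}P_{x_1x_2}\cdots P_{x_{k-1}x_k}\beta_{x_k}.
\end{equation}
Two sequences are neighbors if they have a point in common. Let $S\subseteq T$ be the union of the arcs and of the cycles connected to them. For $U\subseteq T$, we denote by $P_U$ the restriction of $P$ to $U\times U$.

\begin{proposition}\label{prop:switch}
For all $u\in[0,\infty)^T$,
\[
\Eb\big[\Var\big(u\cdot Y\bigm||Y|\big)\big]\le\Eb\bigg[\sum_{x,y\in T\setminus S}u_x\,(I-P_{T\setminus S})^{-1}(x,y)\,u_y\bigg].
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: Switching.} Write $Y_x=\sigma_xR_x$ with $R=|Y|$, and add a vertex $o$ with $\sigma_o=1$. Given $R$, the signs form an Ising model on the complete graph over $T\cup\{o\}$, with couplings $J_{xy}=P_{xy}R_xR_y$ and $J_{xo}=\beta_xR_x$. We denote its expectation by $\langle\cdot\rangle$.

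A \emph{current} $\nb$ assigns a non-negative integer to each edge, and has weight $w(\nb)=\prod_eJ_e^{\nb_e}/\nb_e!$. Its set of sources $\partial\nb$ consists of the vertices at which the sum of $\nb$ over the incident edges is odd. Let $S(\nb)$ be the set of points of $T$ joined to $o$ by edges with $\nb_e>0$. With $Z_E:=\sum_{\partial\nb=E}w(\nb)$ and $xy:=\{x\}\triangle\{y\}$, we have $\langle\sigma_x\sigma_y\rangle=Z_{xy}/Z_\emptyset$. The switching lemma \cite{GHS70,Ai82} states that
\[
Z_{xo}\,Z_{yo}=\sum_{\partial\nb=xy,\ \partial\nb'=\emptyset}w(\nb)w(\nb')\,\ind\{y\in S(\nb+\nb')\}.
\]
Since $S(\nb)\subseteq S(\nb+\nb')$, we get, for all $x,y\in T$ (possibly equal),
\begin{equation}\label{eq:cov}
\langle\sigma_x\sigma_y\rangle-\langle\sigma_x\rangle\langle\sigma_y\rangle\le\frac1{Z_\emptyset}\sum_{\partial\nb=xy}w(\nb)\,\ind\{y\notin S(\nb)\}.
\end{equation}

\textbf{Step 2: Conditioning on the cluster.} A current contributing to \eqref{eq:cov}, with $T\setminus S(\nb)=U$, consists of a connected sourceless current on $(T\setminus U)\cup\{o\}$ and of an arbitrary current on $U$ with sources $xy$. From now on, let $\nb$ be a random sourceless current which, given $R$, has law $w(\cdot)/Z_\emptyset$, and let $U:=T\setminus S(\nb)$. The right-hand side of \eqref{eq:cov} is then
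\[
\Eb\big[\ind\{x,y\in U\}\,\langle\sigma_x\sigma_y\rangle_U\bigm|R\big],
\]
where $\langle\cdot\rangle_U$ is the Ising model which uses only the edges inside $U$.

The pair $(R,\nb)$ has a density proportional to $\prod_xe^{-(1-P_{xx})R_x^2/2}\,w(\nb)\,\ind\{\partial\nb=\emptyset\}$. This expression factorizes once $U$ is fixed. Hence, conditionally on $U$, the vector $(R_x)_{x\in U}$ is distributed as the absolute value of a centered Gaussian vector with covariance $(I-P_U)^{-1}$, whose signs have conditional law $\langle\cdot\rangle_U$. Multiplying \eqref{eq:cov} by $R_xR_y$ and taking expectations, we obtain
\[
\Eb\big[\Cov(Y_x,Y_y\mid R)\big]\le\Eb\big[\ind\{x,y\in U\}\,(I-P_U)^{-1}(x,y)\big].
\]

\textbf{Step 3: Law of the cluster.} It remains to see that $S(\nb)$ has the same law as $S$, which is a form of the correspondence in \cite{LW16}. Let $\mathcal Z(P,\beta)$ be the integral of \eqref{eq:density}, so that
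\[
\log\mathcal Z(P,\beta)=\frac{|T|}2\log(2\pi)+\sum_{k\ge1}\frac1{2k}\,\mathrm{tr}(P^k)+\frac12\sum_{k\ge0}\beta\cdot P^k\beta .
\]
Given numbers $s_e\in[0,1]$, let $P^s$ and $\beta^s$ be obtained by multiplying $P_{xy}$ by $s_{xy}$ for $x\ne y$, and $\beta_x$ by $s_{xo}$. Then $\Eb[\prod_es_e^{\nb_e}]=\mathcal Z(P^s,\beta^s)/\mathcal Z(P,\beta)$. By Campbell's formula, this is also the generating function of the numbers of steps along the edges made by the process \eqref{eq:intensities}, if each arc is viewed as starting and ending at $o$.
\end{proof}

\section{Random walk loop soup with marks} \label{sec:marks}

We now apply Proposition~\ref{prop:switch} to noisy observations of a discrete GFF. The result is stated in Section~\ref{subsec:setting}. It relies on an estimate for two random walks, which we derive in Section~\ref{subsec:contact}, and its proof is completed in Section~\ref{subsec:wrap}. In this section and the next one, $D=(0,1)^2$, and we fix $a>0$ and a test function $f$ with $\int f=1$.

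\subsection{Setting and statement} \label{subsec:setting}

For an integer $n\ge2$ and a real number $t>0$, let
\[
N:=n^4,\qquad V:=D\cap N^{-1}\Zb^2,\qquad T:=D\cap n^{-1}\Zb^2,\qquad\eta:=t/n .
\]
We always let $n\to\infty$ before $t\to\infty$. By a \emph{walk}, we mean the continuous-time random walk on $N^{-1}\Zb^2$ which jumps to each neighbor at rate $N^2$. Its local time $\ell_x$ is $N^2$ times the time spent at $x$, and $\zeta$ is its exit time from $V$. Let $G_N(x,y):=\Eb^x[\ell_y(\zeta)]$. Thus $G_N=(-\Delta_N)^{-1}$, where $\Delta_N$ is the graph Laplacian on $V$ with Dirichlet boundary conditions.

Let $Y=(Y_x)_{x\in T}$ be the Gaussian vector with
\begin{equation}\label{eq:Y}
\Eb[Y_x]=a\sqrt\eta,\qquad\Cov(Y_x,Y_y)=\ind_{x=y}+\eta\,G_N(x,y).
\end{equation}
In other words, $Y$ is $\sqrt\eta$ times a discrete GFF, plus independent standard Gaussian variables. For any $y\in\Rb^T$, we write $y(f):=\eta^{-1/2}n^{-2}\sum_{x\in T}f(x)y_x$.

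\begin{proposition}\label{prop:lattice}
With $A$ as in Section~\ref{subsec:fps},
\[
\limsup_{t\to\infty}\,\limsup_{n\to\infty}\,\Eb\big[\Var\big(Y(f)\bigm||Y|\big)\big]\le\Eb\big[G_{D\setminus A}(f,f)\big].
\]
\end{proposition}

\subsubsection*{Marks}

We equip each lattice path, independently, with Poissonian \emph{marks}. They arrive at rate $\eta$ per unit of local time while the path is on $n^{-1}\Zb^2$, and there are none elsewhere. Two paths are said to be \emph{linked} if some point carries a mark of each of them.

For $x\in V$ and $y\in T$, the probability that the walk from $x$ has its first mark at $y$, before time $\zeta$, is
\[
P_{xy}:=\eta\,(-\Delta_N+\eta\ind_T)^{-1}(x,y).
\]
The matrix $P=(P_{xy})_{x,y\in T}$ is symmetric, and counting the marks at $y$ shows that $\sum_{k\ge1}P^k(x,y)=\eta\,G_N(x,y)$. Hence $Y$ has the density \eqref{eq:density}, with $\beta:=a\sqrt\eta\,q$, where $q_x:=1-\sum_yP_{xy}$ is the probability to exit without any mark.

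Now, consider the random walk loop soup in $V$ with intensity $1/2$, and an independent Poisson process of lattice excursions. Their intensity measures are
\[
\frac12\sum_{z\in V}\int_0^\infty\Pb^z\big(\omega|_{[0,s]}\in\cdot\,,\ \omega_s=z,\ s<\zeta\big)\frac{ds}s\qquad\text{and}\qquad\frac{a^2}2\sum_{z\in V}d_z\,\Pb^z\big(\omega|_{[0,\zeta]}\in\cdot\,\big),
\]
where $d_z$ is the number of neighbors of $z$ in $\partial D$. Note that $\sum_zd_zG_N(z,y)=1$, in agreement with our normalization of $\mu^\exc$.

The sequences of marks along these paths form the process \eqref{eq:intensities}. Indeed, rerooting a loop at a uniformly chosen mark, among its $k$ marks, changes the weight $1/s$ into $1/k$. For the excursions, the symmetry of $(-\Delta_N+\eta\ind_T)^{-1}$ gives $\sum_zd_zP_{zx}=\eta q_x$. The sequence $(x_1,\ldots,x_k)$ therefore has intensity $\frac{a^2}2\eta\,q_{x_1}P_{x_1x_2}\cdots P_{x_{k-1}x_k}q_{x_k}$, as required. Consequently, $S$ is the set of points marked by the excursions, and by the loops which are joined to an excursion through a chain of linked paths.

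\subsection{Contact between two random walks} \label{subsec:contact}

In this section, the walks are not killed, and all estimates are uniform in their starting points. We first check that the coarse lattice is visited at the expected rate. Let
\[
L_s:=n^{-2}\sum_{x\in n^{-1}\Zb^2}\ell_x(s).
\]

\begin{lemma}\label{lem:clock}
As $n\to\infty$, we have $L_s\to s$ in probability, uniformly for $s$ in bounded intervals.
\end{lemma}

\begin{proof}
Let $M:=N/n$, so that $L_s=M^2\int_0^s\ind\{\omega_u\in n^{-1}\Zb^2\}\,du$. The walk modulo $n^{-1}\Zb^2$ lives on a torus with $M^2$ vertices, and its Fourier expansion gives
\[
\sup_z\big|M^2\,\Pb^z(\omega_u\in n^{-1}\Zb^2)-1\big|\le\sum_{k\in\Zb^2,\ 0<|k|\le M}e^{-cn^2|k|^2u}.
\]
The integral of the right-hand side over $u>0$ is $O(n^{-2}\log n)$. By the Markov property, $\Eb[L_s]\to s$ and $\Eb[L_s^2]\to s^2$. The uniformity follows since $L$ is monotone.
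\end{proof}

The next lemma says that two walks which come close to each other get linked.

\begin{lemma}\label{lem:contact}
Let $\omega$ and $\omega'$ be two independent walks, and $\eps\in(0,1/2)$. Then,
\[
\lim_{r\to0}\,\limsup_{t\to\infty}\,\limsup_{n\to\infty}\,\sup\,\Pb\left(\begin{array}{c}\dist(\omega[0,\eps],\omega'[0,\eps])<r,\text{ and}\\ \omega|_{[0,2\eps]}\text{ and }\omega'|_{[0,2\eps]}\text{ are not linked}\end{array}\right)=0,
\]
where the supremum is over the starting points.
\end{lemma}

\begin{proof}
Let $k_0<k_1$ be two large integers, and assume that $r\le2^{-k_1}$. We write $\ell$ and $\ell'$ for the local times of the two walks at time $2\eps$, and we consider the measure $\mf:=n^{-2}\sum_{x\in n^{-1}\Zb^2}\ell_x\delta_x$.

\textbf{Step 1: Regularity of the first walk.} We say that $\omega$ is \emph{regular} if
\begin{enumerate}[(a)]
\item $\mf(B(z,\rho))\le\rho^{3/2}$ for all $z\in\Rb^2$ and $1/n\le\rho\le2^{-k_0}$,
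\item $\mf(B(z,2^{-k}))\ge8^{-k}$ for all $z\in\omega[0,\eps]$ and $k_0\le k\le k_1$.
\end{enumerate}
We claim that $\limsup_n\Pb(\omega\text{ is not regular})$ tends to $0$ as $k_0\to\infty$, uniformly in $k_1$.

From any starting point $y$, the expected local time at $x$ up to time $1$ is at most $C\log\big(2+(|x-y|\vee N^{-1})^{-1}\big)$. Recall that $\log N=4\log n$. Hence, for any square $Q$ with side length $\rho\in[1/n,1/2]$, we have $\Eb^y[\mf(Q)]\le C\rho^2\log(1/\rho)$. Kac's moment formula gives $\Eb[\mf(Q)^8]\le C\rho^{16}\log^8(1/\rho)$, so that $\Pb(\mf(Q)>\rho^{3/2}/100)\le C\rho^3$. We sum this bound over the dyadic squares with side length between $1/n$ and $2^{-k_0}$ which lie within distance $k_0$ of the starting point. The total is $O(k_0^22^{-k_0})$, and the walk is unlikely to go farther, which takes care of (a).

With a probability tending to $1$ as $k_0\to\infty$, a Brownian motion on $[0,1]$ moves by less than $2^{-k-1}$ during every time interval of length $2\cdot8^{-k}$, for all $k\ge k_0$. Thus, (b) follows from Donsker's theorem and Lemma~\ref{lem:clock}.

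\textbf{Step 2: One attempt per scale.} We condition on a regular $\omega$, and run $\omega'$ until the first time $\tau'$ at which it is at distance less than $r$ from some point $z\in\omega[0,\eps]$. We may assume that $\tau'\le\eps$. For $k=k_1,k_1-1,\ldots,k_0$ in turn, let \emph{stage $k$} run from the end of the previous stage (from $\tau'$, if $k=k_1$) until $\omega'$ exits $B(z,2^{1-k})$. Let $m_k:=\mf(B(z,2^{-k}))\ge8^{-k}$, and let $I_k$ be the integral over $B(z,2^{-k})$, with respect to $\mf$, of the local time of $\omega'$ during stage $k$.

The stage starts within distance $2^{-k}+1/N$ of $z$. By the standard bounds on the Green's function of a disk \cite{LL10}, the conditional mean of $I_k$ given the past is at least $c\,m_k$. On the other hand, from an arbitrary starting point $y$, this mean would be at most
\[
C\int_{B(z,2^{-k})}\log\frac1{|x-y|\vee N^{-1}}\,\mf(dx)\le Ck\,m_k+C\sum_{j\ge3k}j\,2^{-3j/2}+Cn^{-3/2}\log n\le Ck\,m_k,
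\]
for $n$ large. Here, the first term accounts for $|x-y|\ge8^{-k}$, and we used (a) for the other points. By Kac's formula, the conditional second moment of $I_k$ is at most $Ck\,m_k$ times its conditional mean. The Paley--Zygmund inequality now shows that $I_k\ge c\,8^{-k}$ with conditional probability at least $c/k$.

For $k_0$ large, all stages end before time $\tau'+\eps$ with high probability. Therefore,
\begin{equation}\label{eq:ILT}
n^{-2}\sum_{x\in n^{-1}\Zb^2}\ell_x\ell'_x\ge c\,8^{-k_1},
\end{equation}
except on an event whose probability is, for $n$ large, at most $\prod_{k=k_0}^{k_1}(1-c/k)$ plus a term which vanishes as $k_0\to\infty$.

\textbf{Step 3: Marks.} We may assume that both walks satisfy (a). With $\rho=1/n$, this gives $\ell_x,\ell'_x\le\sqrt n$ on $n^{-1}\Zb^2$, and so $\eta\ell_x,\eta\ell'_x\le1$ for $n$ large. Conditionally on the walks, and on the event \eqref{eq:ILT}, the probability that they are not linked is
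\[
\prod_{x\in n^{-1}\Zb^2}\Big(1-(1-e^{-\eta\ell_x})(1-e^{-\eta\ell'_x})\Big)\le\exp\Big(-\frac{\eta^2}4\sum_{x\in n^{-1}\Zb^2}\ell_x\ell'_x\Big)\le\exp\big(-c\,t^28^{-k_1}\big).
\]
We conclude by letting successively $n$, $t$, $k_1$ and $k_0$ tend to infinity, since $\sum_k1/k=\infty$.
\end{proof}

\subsection{Wrap-up of the proof} \label{subsec:wrap}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
Let $\omega$ be an independent walk with marks, started from $x\in T$ with probability proportional to $f(x)$. Let $\tau$ be the first time at which it has a mark in $S$ or exits $V$. For $x,y\in T\setminus S$, the sum $\sum_{k\ge1}(P_{T\setminus S})^k(x,y)$ is the expected number of marks at $y$ before $\tau$, which is $\eta\,\Eb^x[\ell_y(\tau)\mid S]$. Proposition~\ref{prop:switch} thus gives
\begin{equation}\label{eq:bound}
\Eb\big[\Var\big(Y(f)\bigm||Y|\big)\big]\le\frac1{\eta n^4}\sum_{x\in T}f(x)^2+\Big(\frac1{n^2}\sum_{x\in T}f(x)\Big)\,\Eb\bigg[\int_0^\tau f(\omega_s)\,dL_s\bigg].
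\end{equation}
The first term is $O(1/(tn))$, and the factor in front of the last expectation tends to $1$. Moreover, $L_\zeta$ is bounded in $L^2$ by Kac's formula, since $n^{-2}\sum_{y\in T}G_N(x,y)\le C$ for all $x$. Events of small probability can therefore be neglected.

Fix $\delta>0$. Let $\Pc_n^\delta$ be the finite family made of the lattice loops with duration in $[\delta,1/\delta]$, and of the portions of the lattice excursions after their first visit to $[\delta,1-\delta]^2$. As $n\to\infty$, the pair $(\Pc_n^\delta,\omega|_{[0,\zeta]})$ converges in law, for the uniform convergence of paths and of their durations, to $(\Pc^\delta,B)$. Here, $\Pc^\delta$ is defined in the same way from $(\Lc,\Xi)$, and $B$ is an independent Brownian motion with initial density $f$, stopped on $\partial D$. This is the usual invariance principle for macroscopic loops and excursions, see \cite{LTF07} and \cite[Section 4]{ALS20b}. We realize the convergence almost surely.

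Let $\tau^\delta$ be the first time at which $B$ hits $\partial D$, or a path which is joined to an excursion by a chain of intersecting paths of $\Pc^\delta$. We claim that for every $\eps_0>0$,
\begin{equation}\label{eq:claim}
\limsup_{t\to\infty}\,\limsup_{n\to\infty}\,\Pb(\tau>\tau^\delta+\eps_0)=0 .
\end{equation}
This is clear on the event that $\tau^\delta$ is the exit time of $B$. Otherwise, we select a chain from $B_{\tau^\delta}$ to an excursion, and a pair of intersection times for each two consecutive paths in it. Almost surely, none of these times is the terminal time of its path. Hence, if $\eps<\eps_0/2$ is small, then with high probability they all precede the terminal times by more than $4\eps$.

Call \emph{piece} of a lattice path its restriction to $[u,u+2\eps]$, where $u$ is a multiple of $\eps$ and $u+3\eps$ is at most the duration of the path. Call a pair of pieces, taken from two distinct paths of $\Pc_n^\delta\cup\{\omega\}$, \emph{bad} if their first halves are at distance less than $r$, but the pieces are not linked. For any fixed $r$, and $n$ large, each selected intersection gives two pieces whose first halves are at distance less than $r$. If there is no bad pair, then the marks of all the lattice paths of the chain lie in $S$, and $\omega$ has a mark in $S$ before time $\tau^\delta+2\eps$.

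It remains to count the bad pairs. The intensity of $\Pc_n^\delta$ has bounded total mass, and the expected number of pieces per path is bounded. By the Markov property, a piece of $\omega$ or of an excursion has a law dominated by that of a free walk. For a loop, the same holds up to a factor $C(\delta,\eps)$: we drop the condition to stay in $V$, and use the local limit theorem for the remaining time, which is at least $\eps$. By Palm's formula, the expected number of bad pairs is thus at most $C(\delta,\eps)$ times the supremum in Lemma~\ref{lem:contact}. Letting $n\to\infty$, $t\to\infty$, $r\to0$ and $\eps\to0$, in this order, we get \eqref{eq:claim}.

By \eqref{eq:bound}, \eqref{eq:claim} and Lemma~\ref{lem:clock}, the left-hand side in the proposition is at most $\Eb[\int_0^{\tau^\delta}f(B_s)\,ds]$. Every finite chain belongs to $\Pc^\delta$ for $\delta$ small. Hence, as $\delta\to0$, the time $\tau^\delta$ decreases to the hitting time of the connected set $A^\circ\cup\partial D$, which by (H) is the hitting time of $A$. The last expectation therefore tends to $\Eb[G_{D\setminus A}(f,f)]$.
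\end{proof}

\section{From the lattice to the Wick square} \label{sec:transfer}

We now show that $|Y|$ can be simulated from $W$. In Section~\ref{subsec:circle}, we express $Y$ in terms of circle averages of $\Psi$. We then prove in Section~\ref{subsec:squares} that $W$ determines the squares of these averages up to $o(1)$, which is precisely the accuracy needed at the signal-to-noise ratio $\eta=t/n$. Theorem~\ref{thm:fps} follows in Section~\ref{subsec:proof_fps}. Until the last step of that proof, $t$ is fixed.

\subsection{Circle averages} \label{subsec:circle}

The potential kernel of the walk satisfies $\mathfrak a(0)=0$ and
\[
\mathfrak a(z)=\frac1{2\pi}\log(N|z|)+c_0+O\big((N|z|)^{-2}\big),
\]
for a constant $c_0$, and $G_N(x,y)=\Eb^x[\mathfrak a(\omega_\zeta-y)]-\mathfrak a(x-y)$, see \cite[Chapter 4]{LL10}. Let $r_n:=e^{-2\pi c_0}/N$. For $x\in T$, let $h_x$ be the average of $\Psi$ on the circle $\partial B(x,r_n)$, and let
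\[
\wt Y_x:=\sqrt\eta\,h_x+\xi_x,
\]
where the $\xi_x$ are independent standard Gaussian variables, independent of $\Psi$.

\begin{lemma}\label{lem:TV1}
As $n\to\infty$, the total variation distance between the laws of $\wt Y$ and $Y$ tends to $0$, and $\wt Y(f)\to\Psi(f)$ in $L^2$.
\end{lemma}

\begin{proof}
We have $\Cov(h_x,h_y)=G(x,y)$ for $x\ne y$, and $\Var(h_x)=\frac1{2\pi}\log N+c_0+g(x,x)$. The convergence of $\wt Y(f)$ follows from that of the corresponding Riemann sums, since the noise contributes $O(1/(tn))$ to the variance.

For $y\in T$, odd reflection of $G(\cdot,y)$ in the sides of the square extends $g(\cdot,y)$ to a harmonic function on the $1/(2n)$-neighborhood of $\ol D$, bounded by $C\log n$. Its fourth derivatives are thus $O(n^4\log n)$ on $\ol D$, and so
\[
\Eb^x[g(\omega_\zeta,y)]=g(x,y)+O(N^{-2}n^4\log n).
\]
For $z\in\partial D$, we have $\mathfrak a(z-y)=g(z,y)+\frac1{2\pi}\log N+c_0+O(n^2/N^2)$. It follows that $G_N(x,y)=\Cov(h_x,h_y)+O(n^{-3})$ for all $x,y\in T$, including $x=y$.

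Hence, $Y$ and $\wt Y$ have the same mean, their covariance matrices are both at least $I$, and the difference of these matrices has Hilbert--Schmidt norm $O(\eta\,n^2n^{-3})=o(1)$. The relative entropy of the two laws is at most a constant times the square of this norm.
\end{proof}

\subsection{Two fields with the same Wick square} \label{subsec:squares}

Let $\Psi$ and $\Psi'$ be two copies of the field which are conditionally independent given $W$. In particular, they have the same Wick square. We define $h'_x$ and $\wt Y'$ from $\Psi'$, using an independent noise.

\begin{lemma}\label{lem:squares}
As $n\to\infty$, $\max_{x\in T}\Eb\big[(h_x^2-h_x'^2)^2\big]\to0$.
\end{lemma}

The reason is that $|h_x|$ is large. Near $x$, the Wick square is then an almost linear function of the field, from which the local fluctuations can be recovered and subtracted.

\begin{proof}
We argue along an arbitrary sequence $x=x_n\in T$. Let $\wh\Psi_k$ and $\wh W_k$, $k\in\Zb$, be the Fourier coefficients of $\theta\mapsto\Psi(x+r_ne^{i\theta})$ and $\theta\mapsto W(x+r_ne^{i\theta})$. They are defined as limits in $L^2$ of mollifications, since $G$ is square-integrable on the circle, and so $\wh W_k$ is determined by $W$. For the same reason, the Wick square on the circle can also be computed by truncating the Fourier series:
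\[
\wh W_k=\sum_{j\in\Zb}\big(\wh\Psi_j\wh\Psi_{k-j}-c_{j,k-j}\big)\quad\text{in }L^2,
\]
where $c_{j,j'}:=\Eb[\wh\Psi_j\wh\Psi_{j'}]-\Eb[\wh\Psi_j]\,\Eb[\wh\Psi_{j'}]$. We isolate the terms containing $h:=h_x=\wh\Psi_0$, and write
\[
U_0:=\wh W_0+c_{0,0}=h^2+R_0,\qquad U_k:=\wh W_k+2c_{0,k}=2h\,\wh\Psi_k+R_k\quad(k\ne0),
\]
where $R_k$ is the sum over $j\notin\{0,k\}$. The variables $U_k$ are the same for $\Psi$ and $\Psi'$.

The covariance of $\Psi$ on the circle equals $-\frac1{2\pi}\log|e^{i\theta}-e^{i\theta'}|$, plus a constant, plus an error which is uniformly $o(1)$, because $\dist(x,\partial D)\ge1/n$ and $r_n=O(n^{-4})$. Therefore, for every $J\ge1$,
\begin{equation}\label{eq:HS}
\sum_{|j|,|j'|\ge J}|c_{j,j'}|^2\le C/J+o(1).
\end{equation}
In particular, all the $R_k$, and the $\wh\Psi_k$ with $k\ne0$, are bounded in $L^2$. On the other hand, $\Var(h)\to\infty$, so that $|h|\to\infty$ in probability. For each fixed $k\ne0$, we deduce that
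\[
\frac{|U_k|^2}{4U_0}-|\wh\Psi_k|^2\longrightarrow0\quad\text{in probability}.
\]
The same holds for $\Psi'$. Hence $|\wh\Psi_k|^2-|\wh\Psi'_k|^2\to0$ in probability, and also in $L^2$, since all the moments of these variables are bounded. Finally,
\[
h_x^2-h_x'^2=R'_0-R_0=\sum_{k\ne0}\big(|\wh\Psi'_k|^2-|\wh\Psi_k|^2\big).
\]
By \eqref{eq:HS}, the sum over $|k|\ge J$ has second moment at most $C/J+o(1)$. We let $n\to\infty$, and then $J\to\infty$.
\end{proof}

\begin{lemma}\label{lem:TV2}
As $n\to\infty$, the total variation distance between the laws of $(\Psi,|\wt Y|)$ and $(\Psi,|\wt Y'|)$ tends to $0$.
\end{lemma}

\begin{proof}
For $v\ge0$, the variable $|\pm\sqrt v+\xi|$ has density $p_v(y)=\sqrt{2/\pi}\,e^{-(y^2+v)/2}\cosh(y\sqrt v)$ on $(0,\infty)$. We have
\[
\partial_v\log p_v(y)=-\frac12+\frac{y\tanh(y\sqrt v)}{2\sqrt v},\qquad0\le\frac{y\tanh(y\sqrt v)}{\sqrt v}\le y^2\wedge\frac y{\sqrt v}.
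\]
The Fisher information is thus bounded uniformly in $v$, and so $\|\sqrt{p_v}-\sqrt{p_{v'}}\|_2\le C|v-v'|$. Squared Hellinger distances are subadditive for product measures. Hence, given $(\Psi,\Psi')$, the total variation distance between the conditional laws of $|\wt Y|$ and $|\wt Y'|$ is at most
\[
C\eta\,\Big(\sum_{x\in T}(h_x^2-h_x'^2)^2\Big)^{1/2}.
\]
Since $\eta^2|T|\le t^2$, the expectation of this bound tends to $0$ by Lemma~\ref{lem:squares}.
\end{proof}

\subsection{Consequence: the first passage set} \label{subsec:proof_fps}

\begin{proof}[Proof of Theorem~\ref{thm:fps}]
For $K>0$, let $\chi_K(y):=y^2\wedge K$, which is bounded and Lipschitz, and let
\[
V_K:=\Eb\Big[\inf_{z\in\Rb}\Eb\big[\chi_K(\Psi(f)-z)\bigm|W\big]\Big].
\]
For any law on $\Rb$ with a finite variance, the infimum increases to that variance as $K\to\infty$. Indeed, the minimizers remain bounded, and Fatou's lemma applies. Hence, $V_K$ increases to $\Eb[\Var(\Psi(f)\mid W)]$.

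Let $F$ be the function, depending on $n$ and $t$, such that $F(|Y|)=\Eb[Y(f)\mid|Y|]$. Since $\wt Y'$ and $\Psi$ are conditionally independent given $W$, we have, as $n\to\infty$,
\begin{align*}
V_K&\le\Eb\big[\chi_K\big(\Psi(f)-F(|\wt Y'|)\big)\big]\\
&=\Eb\big[\chi_K\big(\Psi(f)-F(|\wt Y|)\big)\big]+o(1)&&\text{by Lemma~\ref{lem:TV2}}\\
&=\Eb\big[\chi_K\big(Y(f)-F(|Y|)\big)\big]+o(1)&&\text{by both parts of Lemma~\ref{lem:TV1}}\\
&\le\Eb\big[\Var\big(Y(f)\bigm||Y|\big)\big]+o(1).
\end{align*}
We let $n$, $t$ and $K$ tend to infinity, in this order. Proposition~\ref{prop:lattice} yields
\[
\Eb\big[\Var(\Psi(f)\mid W)\big]\le\Eb\big[G_{D\setminus A}(f,f)\big].
\]
Comparing with \eqref{eq:orthogonal}, we see that $\nu(f)$ is determined by $W$. This holds for a countable dense family of test functions, so $\nu$ is determined by $W$. By Lemma~\ref{lem:wick}, the set $A$ is determined by $W$ as well, and $\Eb[\Psi\mid W]=\nu$.
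\end{proof}

\section{Reconstruction of the clusters} \label{sec:clusters}

In this last section, we probe a loop soup by adding independent loops and excursions to it. This gives the first assertion of Theorem~\ref{thm:main} in Section~\ref{subsec:direct}, and the second one in Section~\ref{subsec:converse}. We then turn to two-valued sets in Section~\ref{subsec:tvs}.

We take $D$ to be the unit disk, and let $\Lc$ have intensity $\alpha\in(0,1/2]$. Let $\Mc$ be a BLS with intensity $1/2-\alpha$ (empty if $\alpha=1/2$), and let $\Xi$ be a Poisson process with intensity $\frac{a^2}2\mu^\exc$, all independent. Then $\Nc:=\Mc\cup\Xi$ is a Poisson process of paths, and Section~\ref{subsec:fps} applies to $\Lc\cup\Nc$.

\subsection{From the occupation field to the clusters} \label{subsec:direct}

For an excursion $e$, let $K(e):=\Lambda(e\cup\partial D,\Lc)$. We first show that the effect of $\Nc$ can be undone by removing finitely many paths.

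\begin{lemma}\label{lem:undo}
Fix an excursion $e$, and an open disk $B$ with $\ol B\subseteq D$. Almost surely on the event $\{K(e)\cap\ol B=\emptyset\}$, there is a subset $\Nc'\subseteq\Nc$ with finite complement such that
\[
A(\Lc\cup\Nc'\cup\{e\})\cap B=\emptyset .
\]
\end{lemma}

\begin{proof}
Let $O$ be the component of $D\setminus K(e)$ which contains $\ol B$. It is simply connected and, conditionally on $K(e)$, the loops of $\Lc\cup\Mc$ in $O$ form a BLS with intensity $1/2$. Let $H$ be the union of $\ol B$ and of the clusters of this BLS which meet $\ol B$. By Theorem~\ref{thm:SW}, $H$ lies at a positive distance from $K(e)$. Only finitely many paths of $\Nc$ meet both $H$ and $K(e)$, and we obtain $\Nc'$ by removing them.

The loops of $\Lc$ which meet $K(e)$ are contained in it, and $K(e)\supseteq\partial D$. Consequently, every path of $\Lc\cup\Nc'\cup\{e\}$ which meets $H$ is a loop in $O$, and is thus contained in $H$. A chain starting from $B$ therefore never reaches an excursion.
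\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, first assertion]
Let $\Lc$ and $\Lc'$ be conditionally independent copies given the occupation field. Take $\Nc$ independent of both, with $a=1$. Let $(e_j)_{j\ge1}$ be a further independent sequence of i.i.d.\ excursions, with a law equivalent to $\mu^\exc$. By the support theorem for Brownian motion, this sequence is a.s.\ dense among the curves in $\ol D$ with endpoints on $\partial D$, for the uniform distance modulo parametrization.

\textbf{Step 1: Probing with one excursion.} By Theorems~\ref{thm:ALS} and~\ref{thm:fps}, the set $A(\Lc\cup\Nc)$ is a measurable function of $X_\Lc+X_\Mc+X_\Xi$. Hence, it equals $A(\Lc'\cup\Nc)$ a.s. By (H) and Palm's formula, we deduce that a.s.,
\begin{equation}\label{eq:dichotomy}
\text{every loop of $\Lc'$ which meets $A(\Lc\cup\Nc)$ is contained in it.}
\end{equation}
By Palm's formula again, removing finitely many points from a Poisson process, or adding one whose law is absolutely continuous with respect to the intensity, preserves almost sure properties. Thus, a.s., \eqref{eq:dichotomy} also holds with $\Nc'\cup\{e_j\}$ in place of $\Nc$, for all $j$ and all $\Nc'\subseteq\Nc$ with finite complement. We claim that a.s., for all $j$,
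\begin{equation}\label{eq:dichotomy2}
\text{every loop of $\Lc'$ which meets $K(e_j)$ is contained in $K(e_j)$.}
\end{equation}
Otherwise, some $\gamma\in\Lc'$ would meet both $K(e_j)$ and a disk $B$ with rational parameters such that $\ol B\subseteq D\setminus K(e_j)$. With $\Nc'$ given by Lemma~\ref{lem:undo}, the set $A(\Lc\cup\Nc'\cup\{e_j\})$ contains $K(e_j)$ and avoids $B$, which contradicts \eqref{eq:dichotomy}.

\textbf{Step 2: Isolating a cluster.} For $z\in D$, let $[z]$ be the closed cluster of $\Lc$ containing $z$ if there is one, and $[z]:=\{z\}$ otherwise. By Lemma~\ref{lem:topology}, these sets form a partition of $D$. By the same lemma and (H), a point $w\in D$ belongs to $K(e_j)$ if and only if $[w]$ meets $e_j$.

Let $\gamma\in\Lc'$, and $\wh\gamma:=\bigcup_{w\in\gamma}[w]$. This is a connected compact subset of $D$, again by Lemma~\ref{lem:topology}. Let $z$ be a point of $\wh\gamma$ which is closest to $\partial D$, and let $I$ be a shortest segment from $z$ to $\partial D$, so that $I\cap\wh\gamma=\{z\}$. We show that $\gamma\subseteq[z]$.

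Suppose that there is $w\in\gamma\setminus[z]$. Then $[w]\subseteq\wh\gamma\setminus\{z\}$, so $[w]$ lies at a positive distance from $I$. By density, some $e_j$ stays close enough to $I$ to avoid $[w]$, and makes a small circuit around $z$ which separates $z$ from $w$. This $e_j$ meets the connected set $\wh\gamma$, which means that $K(e_j)$ meets $\gamma$. But $w\notin K(e_j)$, in contradiction with \eqref{eq:dichotomy2}.

\textbf{Step 3: Conclusion.} We have shown that each loop of $\Lc'$ lies in a closed cluster of $\Lc$. As the latter are pairwise disjoint, each closed cluster of $\Lc'$ lies in a closed cluster of $\Lc$. The same is true with the roles of $\Lc$ and $\Lc'$ exchanged, and so $\Cf(\Lc)=\Cf(\Lc')$ a.s.
\end{proof}

\subsection{From the clusters to the occupation field} \label{subsec:converse}

\begin{proof}[Proof of Theorem~\ref{thm:main}, second assertion]
By (H), a path of $\Nc$ meets a cluster of $\Lc$ if and only if it meets its closure. Hence, $A=A(\Lc\cup\Nc)$ is determined by $(\Cf(\Lc),\Nc)$. Since $\Nc$ is independent of $\Lc$, and $W=2(X_\Lc+X_\Mc+X_\Xi)$, we get for every test function $f$
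\begin{align*}
\Eb\big[\Var(X_\Lc(f)\mid\Cf(\Lc))\big]&=\tfrac14\,\Eb\big[\Var(W(f)\mid\Cf(\Lc),\Nc)\big]\\
&\le\tfrac14\,\Eb\big[\Var(W(f)\mid A)\big]=\tfrac12\iint f(x)\,\Eb\big[G_{D\setminus A}(x,y)^2\big]f(y)\,dx\,dy,
\end{align*}
using Lemma~\ref{lem:wick}(ii). The left-hand side does not depend on $a$. As $a\to\infty$, any two given distinct points are separated by an excursion of $\Xi$ with probability tending to $1$. The right-hand side thus tends to $0$, by dominated convergence.
\end{proof}

\subsection{Consequence: two-valued sets} \label{subsec:tvs}

We use the following facts from \cite{ASW19,AS18,ALS20a}. For $a,b\ge0$ with $a+b\ge2\lambda$, the set $\Ab_{-a,b}$ is the unique thin local set of $\Phi$, connected to the boundary, whose harmonic function is equal to $-a$ or $b$ on each complementary component. We call this value the \emph{label} of the component. The set and its labels are determined by $\Phi$. The set increases with $a$ and $b$, and it is contained in the first passage set of $\Phi+a$ down to level $0$. In the coupling \eqref{eq:coupling}, $\Ab_{-2\lambda,2\lambda}$ is the $\mathrm{CLE}_4$ carpet, with labels $2\lambda\sigma_C$. Finally, for $\lambda\le b<2\lambda$, the set $\Ab_{-b,b}$ determines its labels up to a global sign \cite{AS18}.

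\begin{proof}[Proof of Corollary~\ref{cor:tvs}]
\textbf{Case $b\ge2\lambda$.} By Theorem~\ref{thm:main}, $\wick{\Phi^2}$ determines $\Ab_{-2\lambda,2\lambda}$, so we assume that $b>2\lambda$. In each complementary component $O$, the field is, up to its sign, a GFF $\Psi$ with boundary value $2\lambda$. The Wick square of $\Psi$ differs from $\wick{\Phi^2}$ by a function which depends only on $O$. By Theorem~\ref{thm:fps}, the first passage set $A$ of $\Psi$ is therefore determined by $\wick{\Phi^2}$.

Let $A'\subseteq A$ be the two-valued set of $\Psi$ with labels $0$ and $b$. It is a function of $(A,\Phi^A)$, and so are its labels. As $A'$ is a local set contained in $A$, they are also conditionally independent of $\Phi^A$ given $A$ \cite{SS13}. Hence, they are determined by $A$.

In each component with label $0$, we again have a GFF with zero boundary conditions whose Wick square is known, and we repeat both steps there. Any given point ends up a.s.\ in a component where $\Phi$ has label $\pm b$, after finitely many rounds. This is the usual iterative construction of two-valued sets \cite{ASW19}: by uniqueness, the closure of the union of the explored sets is $\Ab_{-b,b}$. This set is thus determined by $\wick{\Phi^2}$.

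\textbf{Case $\lambda\le b<2\lambda$.} Choose $x,y\in D$ such that the event $E$ that they lie in distinct components of $D\setminus\Ab_{-b,b}$ has positive probability. Let $\tau_x,\tau_y$ be the signs of their labels for $\Ab_{-b,b}$, and $\sigma_x,\sigma_y$ those for $\Ab_{-2\lambda,2\lambda}$. Conditionally on $\Ab_{-b,b}$ and its labels, on $E$, the signs $\sigma_x$ and $\sigma_y$ are independent, with means $\tau_xb/(2\lambda)$ and $\tau_yb/(2\lambda)$. Hence,
\[
\Eb[\ind_E\,\tau_x\tau_y\,\sigma_x\sigma_y]=\Big(\frac b{2\lambda}\Big)^2\,\Pb(E)>0 .
\]
If $\Ab_{-b,b}$ were determined by $\wick{\Phi^2}$, then so would be $\ind_E\,\tau_x\tau_y$. But on $E$, the points $x$ and $y$ are surrounded by distinct $\mathrm{CLE}_4$ loops, and Corollary~\ref{cor:gff} would force the above expectation to vanish.
\end{proof}

\end{document}
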